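\documentclass[12pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{setup}[lemma]{Setup}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\id}{id}

\title{The max-inequality for spectral invariants:\\ a proof for non-negative Hamiltonians\\ and counterexamples in general}
\author{Claude}
\date{Autonomous unpublished manuscript}

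\begin{document}
\maketitle

\begin{abstract}
On a closed semipositive symplectic manifold, we prove that every spectral invariant of a sum of disjointly supported non-negative Hamiltonians equals the largest of the corresponding invariants of the summands. Nothing is assumed about the shape of the supports or the distance between them. For Hamiltonians of arbitrary sign, we show that the max-inequality holds on surfaces of positive genus and fails on every other such manifold. These results answer a question of Polterovich and a question of Buhovsky and Tanny. As an application, we prove Polterovich's Poisson bracket conjecture for covers of bounded multiplicity.
\end{abstract}

\section{Introduction and results.}

Throughout, $(M,\omega)$ is a closed connected semipositive symplectic manifold of dimension $2n\geq2$. The spectral invariants of Schwarz and Oh \cite{Sch,Oh1} associate a number $c(F;a)$ with a Hamiltonian $F:M\times S^1\to\R$ and a non-zero class $a\in QH_*(M)$. We write $c(F):=c(F;[M])$. The \emph{support} of $F$ is the smallest closed subset of $M$ outside of which $F$ vanishes at all times.

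Let $F_1,\dots,F_L$ have pairwise disjoint supports. Humili\`ere, Le Roux and Seyfaddini \cite{HLS} proved that $c(\sum F_i)=\max c(F_i)$ when $M$ is aspherical and the supports lie in disjoint incompressible Liouville domains. They also found an example on $S^2$ in which the left-hand side is strictly smaller. This left open the \emph{max-inequality}
\begin{equation}\label{eq:max}
c(F_1+\dots+F_L;\,a_1*\dots*a_L)\leq\max_i c(F_i;a_i),\qquad a_i\in H_*(M).
\end{equation}
Here and below the product of the classes is assumed to be non-zero.

Ganor and Tanny \cite{GT} treated all homology classes in the setting of \cite{HLS}. Building on \cite{Pol,Sey,Ish}, Tanny \cite{Tan} proved \eqref{eq:max} for $a_i=[M]$ and certain domains with contact type boundary in rational manifolds. The result closest to ours is due to Buhovsky and Tanny \cite{BT}. They allow any semipositive manifold and any domains, but require that the $F_i$ be non-negative and that the domains have disjoint collars $N_i$ whose ``Floer widths'' satisfy $w(N_i)>c(F_i;a_i)-\val(a_i)$. They ask \cite[Question 1]{BT} whether \eqref{eq:max} can ever fail. We show that their width assumption can be removed entirely, and that their sign assumption cannot.

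\subsection{A max formula for non-negative Hamiltonians.}

\begin{thmintro}\label{thm:formula}
Let $F_1,\dots,F_L$ be non-negative Hamiltonians with pairwise disjoint supports. Then, for every non-zero $a\in QH_*(M)$,
\begin{equation}\label{eq:formula}
c(F_1+\dots+F_L;a)=\max_i c(F_i;a).
\end{equation}
In particular, for $a_1,\dots,a_L\in QH_*(M)$,
\begin{equation}\label{eq:BT}
c\Big(\sum_iF_i;\,a_1*\dots*a_L\Big)\leq\sum_i\val(a_i)+\max_i\{c(F_i;a_i)-\val(a_i)\}.
\end{equation}
\end{thmintro}

Inequality \eqref{eq:BT} is the conclusion of \cite[Theorem 2]{BT}. Our proof does not try to prevent Floer trajectories from travelling between the supports. Instead, we use that the Floer complexes of $F+G$, $F$, $G$ and $0$ form a square which is acyclic at every action level, a property that can be checked on trajectories of very small energy. This mechanism is due to Varolgunes \cite{Var}, who used it to prove the Mayer--Vietoris property of relative symplectic cohomology. That property was applied to heavy sets in \cite{MSV}. Our observation is that the square gives the exact formula \eqref{eq:formula}, because its last corner has zero boundary depth.

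The first part of the next corollary produces spectral killers, in the sense of \cite{Sey,Tan}, without the width assumption of \cite[Proposition 3]{BT}. The second part answers a question of Polterovich, recorded in \cite[Question 1]{Sey} and settled there for small balls in monotone manifolds.

\begin{corintro}\label{cor:disp}
\begin{enumerate}
\item Let $F\geq0$, and let $\chi:M\to[0,1]$ be smooth and equal to $1$ near $\supp F$. For $a\ne0$ put $\lambda:=c(F;a)-\val(a)$. Then $c(F-\lambda\chi;a)=\val(a)$.
\item Let $U_1,\dots,U_L$ be pairwise disjoint open sets with displacement energies $e(U_i)$. Every Hamiltonian $H$ supported in $\bigcup U_i$, of any sign, satisfies $|c(H)|\leq\max_i e(U_i)$.
\end{enumerate}
\end{corintro}

\subsection{The max-inequality for Hamiltonians of arbitrary sign.}

The following theorem answers \cite[Question 1]{BT} for each $M$.

\begin{thmintro}\label{thm:sign}
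\begin{enumerate}
\item If $M$ is a surface of positive genus, then \eqref{eq:max} holds for all disjointly supported Hamiltonians.
\item If $M=S^2$ or $\dim M\geq4$, there is $\kappa>0$ with the following property. For every $\varepsilon>0$ there are disjointly supported Hamiltonians $F$ and $G$, with $G\geq0$, such that
\[
c(F)\geq\kappa,\qquad c(G)\geq\kappa,\qquad c(F+G)\geq c(F)+c(G)-\varepsilon .
\]
For $\varepsilon<\kappa$ this gives $c(F+G)>\max\{c(F),c(G)\}$.
\end{enumerate}
\end{thmintro}

Thus a single summand that changes sign can bring $c(F+G)$ arbitrarily close to the upper bound given by subadditivity. This happens even on aspherical manifolds such as $T^4$. In our examples $G$ is supported in a thin neighborhood of a piece of hypersurface, and $F$ is uniformly close to a generator of a contractible loop.

\subsection{Application to the Poisson bracket invariant.}

For an open cover $\cU=\{U_1,\dots,U_N\}$ of $M$, Polterovich's invariant \cite{Pol} is
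\[
pb(\cU):=\inf_{\{f_i\}}\ \max_{x,y\in[-1,1]^N}\Big\|\Big\{\sum_ix_if_i,\sum_jy_jf_j\Big\}\Big\|,
\]
where $\|\cdot\|$ is the uniform norm and $\{f_i\}$ runs over smooth partitions of unity with $\supp f_i\subset U_i$. His conjecture is that $pb(\cU)\geq C_M/e(\cU)$, where $e(\cU):=\max_ie(U_i)$. It is known for surfaces \cite{BLT,Pay}. In higher dimensions, the bounds we know of decay either with $N$ \cite{EPZ}, or with the degree $d(\cU):=\max_i\#\{j:\overline U_i\cap\overline U_j\neq\emptyset\}$ \cite{Pol,Sey,Ish,Tan,BT}. The latter bounds need further assumptions on the sets or on the manifold.

We remove these assumptions, and replace the degree by the \emph{multiplicity}
\[
m(\cU):=\max_{x\in M}\#\{i:x\in U_i\}.
\]
One always has $m(\cU)\leq d(\cU)$, and covers of bounded multiplicity can have arbitrarily large degree.

\begin{thmintro}\label{thm:pb}
Every finite cover $\cU$ of $M$ by displaceable open sets satisfies
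\[
pb(\cU)\geq\frac{1}{4\,m(\cU)^2\,e(\cU)}\qquad\text{and}\qquad pb(\cU)\geq\frac{4}{d(\cU)^2\,e(\cU)}.
\]
\end{thmintro}

We do not prove the conjecture for covers of unbounded multiplicity.

\begin{rem}[Foundations]
As in \cite{BT}, semipositivity is assumed only in order to work with the classical construction of Floer homology. Varolgunes constructs his square on all closed symplectic manifolds, using virtual techniques. We therefore expect the results to hold in that generality, but do not claim this here.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

We use the conventions of \cite{BT}. Semipositivity means that no $A\in\pi_2(M)$ has both $\omega(A)>0$ and $3-n\leq c_1(A)<0$. Coefficients are taken in a field.

\subsection{Floer complexes and continuation maps.}

The references for this subsection are \cite{HS,MS,Sal}. The vector field $X_H$ is defined by $\omega(X_H,\cdot)=-dH$, and $\varphi^t_H$ is its flow. By an \emph{orbit} we mean a contractible $1$-periodic orbit. A capped orbit $\bar x=(x,D)$, considered modulo $\ker\omega\cap\ker c_1$, has action
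\[
\cA_H(\bar x)=\int_0^1H(x(t),t)\,dt-\int_D\omega .
\]
The set $\spec(H)$ of these actions has measure zero \cite{Sch,Oh1}.

For non-degenerate $H$, the complex $CF(H)$ consists of formal sums of capped orbits with finitely many terms above each action level. The action $\cA(\alpha)$ of a chain is the largest action of its terms, and $\cA(0)=-\infty$. We normalize the degree so that it is the Morse index when $H$ is a $C^2$-small Morse function.

The differential and the continuation maps count finite energy solutions $u:\R\times S^1\to M$ of
\[
\partial_su+J(\partial_tu-X_{H_s}(u))=0,
\]
where $H_s=H_\pm$ for $\pm s\gg0$. If $u$ connects $\bar x_-$ to $\bar x_+$, and $E(u):=\iint|\partial_su|^2$, then
\begin{equation}\label{eq:energy}
\cA_{H_-}(\bar x_-)-\cA_{H_+}(\bar x_+)=E(u)-\iint(\partial_sH)(u)\,ds\,dt .
\end{equation}
We call this number the \emph{action drop} of $u$.

Given finitely many non-degenerate Hamiltonians, we fix one generic compatible $J$. Each Hamiltonian can then be made regular by an arbitrarily $C^\infty$-small perturbation that vanishes to second order along its orbits. This changes neither the orbits nor their actions. Homotopies, and one-parameter families of homotopies, can be made regular by arbitrarily small perturbations that fix their ends. A regular family running from one broken homotopy to another gives a chain homotopy between the two compositions of continuation maps. Finally, the homology of $CF(H)$ is identified with $QH_*(M)$, and continuation maps respect these identifications.

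\subsection{Spectral invariants.}

The number $c(H;a)$ is the infimum of $\cA(\alpha)$ over the cycles $\alpha$ representing $a$. It extends to all continuous functions on $M\times[0,1]$, and has the following properties \cite{Sch,Oh1,MS}.
\begin{itemize}
\item (stability) $\int_0^1\min_M(F-G)\,dt\leq c(F;a)-c(G;a)\leq\int_0^1\max_M(F-G)\,dt$. In particular $c$ is monotone, and $c(F+\lambda;a)=c(F;a)+\lambda$ for $\lambda\in\R$.
\item (normalization) $c(0;a)=\val(a)$, the Novikov valuation of $a$. It is zero for non-zero $a\in H_*(M)$.
\item (subadditivity) $c(F\#G;a*b)\leq c(F;a)+c(G;b)$, where $F\#G:=F+G\circ(\varphi_F^t)^{-1}$. Note that $F\#G=F+G$ whenever the flow of $F$ preserves $G$.
\item (invariance) $c(F;a)$ depends only on the class of $\{\varphi^t_F\}$ in the universal cover of $\Ham(M)$ and on $\int_0^1\int_MF\,\omega^n\,dt$. Also, $c(F\circ\psi;a)=c(F;a)$ for $\psi\in\Ham(M)$.
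\item (non-degeneracy, \cite{Oh2}) If $H$ is autonomous and $\varphi^1_H\neq\id$, then $c(H)+c(-H)>0$.
\item (energy-capacity inequality, \cite{Ush1}) $c(F)\leq e(\supp F)$. Here $e(X)$ is the infimum of $\int_0^1(\max_MG-\min_MG)\,dt$ over all $G$ with $\varphi_G^1(X)\cap X=\emptyset$.
\end{itemize}

\subsection{Boundary depth.}

We use Usher's bound on the boundary depth \cite{Ush2} in the following form. If $B>\int_0^1(\max_MH-\min_MH)\,dt$, then every boundary $\beta\in CF(H)$ can be written as
\begin{equation}\label{eq:depth}
\beta=\partial\gamma\qquad\text{with}\qquad\cA(\gamma)\leq\cA(\beta)+B .
\end{equation}

\section{An acyclic square and the max formula}\label{sec:square}

In this section we construct the square, state its acyclicity, and deduce Theorem~\ref{thm:formula} and Corollary~\ref{cor:disp}. Let $F,G\geq0$ be disjointly supported. Fix a smooth non-increasing function $b:\R\to[0,1]$ which equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$.

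\begin{setup}[The corners]\label{set:corners}
Take a Morse function $h$ which is negative on $\supp F$, positive on $\supp G$, and has $0$ as a regular value. After multiplying it by a large constant, we have $h<-3$ on $\supp F$, $h>3$ on $\supp G$, and no critical values in $[-3,3]$. Put
\[
V:=\{h<0\},\qquad W:=\{h>0\}.
\]
Let $\varepsilon>0$ be so small that $\varepsilon h$ is non-degenerate, the flow of $2\varepsilon h$ has no non-constant closed trajectory of period at most $1$, and $\varepsilon\|b'\|\leq1/2$. Set
\[
F':=F+\varepsilon^2b(h+2),\qquad G':=G+\varepsilon^2b(2-h).
\]
On $\{|h|\leq3\}$, the Hamiltonian $\varepsilon h+F'+G'$ is a function of $h$ with derivative in $[\varepsilon/2,2\varepsilon]$. Hence all its $1$-periodic orbits lie in $\{|h|>3\}$. We make it non-degenerate by adding to $F'$ and $G'$ generic perturbations supported in $\{h<-2\}$ and $\{h>2\}$ respectively, of uniform norm less than $\varepsilon^2$. We keep the notation $F',G'$, and define
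\[
H_{pq}:=\varepsilon h+pF'+qG',\qquad p,q\in[0,1].
\]
The following properties hold by construction.
\begin{itemize}
\item[(a)] $F'$ and $G'$ are non-negative, and supported in $V$ and $W$ respectively.
\item[(b)] $F'>0$ at the critical points of $h$ in $V$, and $G'>0$ at those in $W$.
\item[(c)] $H_{pq}=\varepsilon h$ on $\{|h|\leq1\}$, so no orbit of any $H_{pq}$ meets this set.
\item[(d)] The corners $H_{ij}$, $i,j\in\{0,1\}$, are non-degenerate. Their capped orbits in $V$, and the actions of these, depend only on $i$. Those in $W$ depend only on $j$.
\end{itemize}
\end{setup}

\begin{setup}[The maps]\label{set:maps}
Fix a generic $J$ for the four corners. A \emph{model homotopy} is a homotopy $s\mapsto H_{p(s)q(s)}$, where each of $p,q$ is the constant $0$, the constant $1$, or a translate of $b$. It is an \emph{edge} if one of $p,q$ is constant and the other is $b$.

A \emph{$\delta$-perturbation} of a model homotopy is obtained by adding a function $k(x,t,s)$ with
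\[
\|k\|_{C^3}\leq\delta,\qquad\int_\R\max_{x,t}|\partial_sk|\,ds\leq\delta .
\]
We require that near each of $s=\pm\infty$ the function $k$ is independent of $s$ and vanishes to second order along the orbits of the corresponding corner. For edges we also require that $\partial_sk$ is supported in $\{|s|\leq2\}$.

Choose regular perturbations $f_{ij}$ of the corners, and put $C_{ij}:=CF(f_{ij})$. Regular perturbations of the four edges, with these ends, give chain maps
\[
\Phi_1:C_{11}\to C_{10},\quad\Phi_2:C_{11}\to C_{01},\quad\Psi_1:C_{10}\to C_{00},\quad\Psi_2:C_{01}\to C_{00}.
\]
The family of model homotopies $(p,q)=(b(s-R),b(s+R))$, $R\in\R$, breaks into the two pairs of edges as $R\to\pm\infty$. Perturb it to a regular family that breaks into the perturbed edges. This gives a map $\Theta:C_{11}\to C_{00}$ with
\[
\Psi_1\Phi_1-\Psi_2\Phi_2=\partial\Theta+\Theta\partial .
\]
For any prescribed $\delta>0$, all these data can be taken to be $\delta$-perturbations of model homotopies.

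On $T:=C_{11}\oplus C_{10}\oplus C_{01}\oplus C_{00}$ define
\[
D(\alpha,\beta_1,\beta_2,\gamma):=\big(\partial\alpha,\ \Phi_1\alpha-\partial\beta_1,\ \Phi_2\alpha-\partial\beta_2,\ \partial\gamma+\Psi_1\beta_1-\Psi_2\beta_2-\Theta\alpha\big).
\]
The relations above give $D^2=0$. The action of an element of $T$ is the largest action of its four components.
\end{setup}

\begin{prop}\label{prop:acyclic}
If $\delta$ is small enough, then $D$ does not increase action, and every cycle $\zeta\in T$ equals $D\xi$ for some $\xi\in T$ with $\cA(\xi)\leq\cA(\zeta)$.
\end{prop}

This is a version of the acyclic square in \cite{Var}. Since that paper uses different foundations, we give a complete proof in Section~\ref{sec:gap}.

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
By induction, it suffices to prove \eqref{eq:formula} for two Hamiltonians $F$ and $G$. The inequality $\geq$ is monotonicity.

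For the converse, let $\lambda>\max\{c(F;a),c(G;a)\}$, and let $\eta>0$ be smaller than the difference of these two numbers. Choose $\varepsilon$, and then $\delta$, so small that Proposition~\ref{prop:acyclic} applies and $\|f_{ij}-iF-jG\|<\eta$ for all $i,j$. By stability, there are cycles $\beta_1\in C_{10}$ and $\beta_2\in C_{01}$ that represent $a$ and have action less than $\lambda$.

Both $\Psi_1\beta_1$ and $\Psi_2\beta_2$ represent $a$ in $C_{00}$ and have action less than $\lambda$. Since $\|f_{00}\|<\eta$, \eqref{eq:depth} provides $\gamma\in C_{00}$ with
\[
\partial\gamma=\Psi_2\beta_2-\Psi_1\beta_1,\qquad\cA(\gamma)\leq\lambda+2\eta .
\]
Thus $(0,\beta_1,\beta_2,\gamma)$ is a cycle in $T$. By Proposition~\ref{prop:acyclic}, it equals $D(\alpha,\beta_1',\beta_2',\gamma')$ with $\cA(\alpha)\leq\lambda+2\eta$. The first two components of this equation are
\[
\partial\alpha=0,\qquad\Phi_1\alpha=\beta_1+\partial\beta_1' .
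\]
Hence $\alpha$ is a cycle that represents $a$ in $C_{11}$, and $c(F+G;a)\leq\lambda+3\eta$. Letting $\eta\to0$ and then decreasing $\lambda$ proves \eqref{eq:formula}.

Subadditivity, applied to $F_i$ and $L-1$ copies of the zero Hamiltonian, gives
\[
c(F_i;a_1*\dots*a_L)\leq c(F_i;a_i)+\sum_{j\neq i}\val(a_j).
\]
Together with \eqref{eq:formula} this yields \eqref{eq:BT}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disp}]
For the first part, note that $\lambda\geq0$. The Hamiltonians $F$ and $\lambda(1-\chi)$ are non-negative and disjointly supported, and $c(\lambda(1-\chi);a)\leq\val(a)+\lambda=c(F;a)$. Theorem~\ref{thm:formula} gives $c(F+\lambda(1-\chi);a)=c(F;a)$, and it remains to subtract $\lambda$.

For the second part, the sets $\supp H\cap U_i$ are compact. So there are autonomous $F_i\geq0$, supported in $U_i$, with $|H|\leq F:=\sum F_i$. By monotonicity and subadditivity,
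\[
-c(F)\leq c(-F)\leq c(H)\leq c(F).
\]
Finally, $c(F)=\max_ic(F_i)\leq\max_ie(U_i)$.
\end{proof}

\section{Floer trajectories with small action drop}\label{sec:gap}

We now prove Proposition~\ref{prop:acyclic}. The Hamiltonians $H_{pq}$ and the structure $J$ are fixed throughout. The constant $\hbar$ below depends on them and may be extremely small. Only its positivity matters, which is why no width assumption is needed.

\begin{lemma}\label{lem:gap}
There is $\hbar>0$ such that the following holds for every $\delta$-perturbation of a model homotopy $H_{p(s)q(s)}$ with $\delta\leq\hbar$.
\begin{enumerate}
\item If a solution from $\bar x_-$ to $\bar x_+$ has action drop at most $\hbar$, then $\bar x_-=\bar x_+$, and the underlying orbit $x$ satisfies
\begin{equation}\label{eq:frozen}
x\subset V\text{ and $p$ is constant,}\qquad\text{or}\qquad x\subset W\text{ and $q$ is constant.}
\end{equation}
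\item If the model is an edge, and $\bar x$ is a capped orbit of its ends satisfying \eqref{eq:frozen}, then there is exactly one solution from $\bar x$ to $\bar x$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $\delta_\nu$-perturbations of models $(p_\nu,q_\nu)$ with $\delta_\nu\to0$, and solutions $u_\nu$ whose action drops $\Delta_\nu$ satisfy $\limsup\Delta_\nu\leq0$. We claim that a subsequence converges in $C^1$, uniformly on $\R\times S^1$, to a trivial cylinder $(s,t)\mapsto x(t)$ over an orbit satisfying \eqref{eq:frozen}.

Since $p_\nu$ and $q_\nu$ are non-increasing, \eqref{eq:energy} gives
\begin{equation}\label{eq:small}
E(u_\nu)+\iint|p_\nu'|\,F'(u_\nu,t)\,ds\,dt+\iint|q_\nu'|\,G'(u_\nu,t)\,ds\,dt\leq\Delta_\nu+\delta_\nu .
\end{equation}
By (a), all three terms are non-negative, so they all tend to zero. Non-constant $J$-holomorphic spheres have energy bounded away from zero. Hence there is no bubbling, and the derivatives of $u_\nu$ are uniformly bounded. Elliptic compactness now gives the following.
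\begin{itemize}
\item[$(*)$] For any sequence $s_\nu$, a subsequence of $u_\nu(s_\nu+\cdot,\cdot)$ converges in $C^1_{loc}$ to an $s$-independent map $x(t)$. This loop is an orbit of $H_{p(s)q(s)}$ for \emph{every} $s$, where $(p,q)$ is the limit of $(p_\nu,q_\nu)(s_\nu+\cdot)$.
\end{itemize}

\emph{Step 1: $u_\nu$ avoids $\{h=0\}$ for large $\nu$.} Otherwise, apply $(*)$ at values $s_\nu$ for which $u_\nu(s_\nu,\cdot)$ meets $\{h=0\}$. The limit contradicts (c). Passing to a subsequence, we assume that all $u_\nu$ lie in $V$. The case of $W$ is symmetric.

\emph{Step 2: $p_\nu$ is constant for large $\nu$.} Otherwise, along a subsequence, $p_\nu(s_\nu+s)=b(s)$ for suitable $s_\nu$. The limit $x$ in $(*)$ lies in $V$, and is an orbit of $\varepsilon h+b(s)F'$ for every $s$. Taking $s=1$ shows that $x$ is a critical point of $h$. The second term in \eqref{eq:small} then converges to $\int_0^1F'(x,t)\,dt$. This is positive by (b), a contradiction.

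\emph{Step 3: convergence.} We may now assume $p_\nu\equiv i\in\{0,1\}$. Every limit in $(*)$ is one of the finitely many orbits of $H_{i0}$ in $V$. As the sequence $s_\nu$ is arbitrary, $\partial_su_\nu\to0$ uniformly, and the $C^1$-distance from $u_\nu(s,\cdot)$ to this finite set tends to zero uniformly in $s$. By continuity in $s$, the nearest orbit is independent of $s$ when $\nu$ is large. Along a subsequence it is also independent of $\nu$. This proves the claim.

For large $\nu$ in this subsequence, both ends of $u_\nu$ equal $x$, and $u_\nu$ is homotopic to the trivial cylinder relative to its ends. So the two cappings agree. Part 1 follows by contradiction.

For part 2, the solutions from $\bar x$ to $\bar x$ have action drop zero, by (d). By the claim, they are all uniformly $C^1$-close to the trivial cylinder over $x$ when $\delta$ is small. Near $x$ the model does not depend on $s$. Its linearized operator $L$ at the trivial cylinder is therefore translation invariant. Since $x$ is non-degenerate, $L:W^{1,r}\to L^r$ is invertible for $2\leq r<\infty$ (see \cite[Lecture 2]{Sal}).

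The trivial cylinder solves the perturbed equation up to an error of size $O(\delta)$, supported in $\{|s|\leq2\}$. So the implicit function theorem gives a solution. Given two solutions, let $\xi$ be their difference in coordinates along $x$. It decays exponentially, and satisfies $(L+L')\xi=0$, where $L'$ is a first order operator with uniformly small coefficients. For small $\delta$ the operator $L+L':W^{1,2}\to L^2$ is invertible, so $\xi=0$. These solutions do not depend on the capping and there are finitely many orbits, so one bound on $\delta$ works for all $\bar x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:acyclic}]
Let $\delta\leq\hbar$. Write $D=D_0+D_1$, where $D_1$ collects the matrix entries that lower action by more than $\hbar$. Split $C_{ij}=C_{ij}^V\oplus C_{ij}^W$ according to the location of the orbits. By Lemma~\ref{lem:gap}, the differentials $\partial$ and the map $\Theta$ contribute nothing to $D_0$. The four edges contribute exactly the maps
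\[
C_{11}^V\to C_{10}^V,\qquad C_{11}^W\to C_{01}^W,\qquad C_{10}^W\to C_{00}^W,\qquad C_{01}^V\to C_{00}^V,
\]
each of the form $\bar x\mapsto\pm\bar x$. By (d), these are action-preserving isomorphisms. In particular, $D$ does not increase action.

Each of the eight summands of $T$ occurs exactly once in this list. Let $P:T\to T$ be the inverse of these isomorphisms on the four targets, and zero on the four sources. Then $P$ does not increase action, and $D_0P+PD_0=\id$. Therefore
\[
DP+PD=\id+Q,\qquad Q:=D_1P+PD_1 .
\]
The operator $Q$ commutes with $D$, because $DP+PD$ does. It lowers action by at least $\hbar$. Hence, for a cycle $\zeta$, the series $\zeta':=\sum_{k\geq0}(-Q)^k\zeta$ converges in $T$ to a cycle with $\cA(\zeta')\leq\cA(\zeta)$. We obtain $\zeta=(\id+Q)\zeta'=D(P\zeta')$, as required.
\end{proof}

\section{Hamiltonians that change sign}

This section proves Theorem~\ref{thm:sign}, starting with the counterexamples.

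\subsection{Counterexamples from contractible loops.}

\begin{lemma}\label{lem:loop}
Suppose that $M=S^2$ or $\dim M\geq4$. There are a Hamiltonian $K$, an open set $O\subset M$, and smooth functions $\ell:O\to\R$ and $H:M\to[0,\infty)$ such that:
\begin{enumerate}
\item $K$ generates a contractible loop in $\Ham(M)$, and $\int_0^1\int_MK\,\omega^n\,dt=0$;
\item $K(x,t)=\ell(x)$ for all $x\in O$ and all $t$;
\item $\supp H\subset\{x\in O:\ell(x)<0\}$, $\{H,\ell\}=0$ and $c(H)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $S^2$, which we may take to be round, let $O=S^2$. Let $K=\ell$ be a multiple of the height function that generates two full turns. This loop is contractible in $SO(3)$. Let $H\geq0$ be a non-zero function of $\ell$ supported in $\{\ell<0\}$.

Now let $n\geq2$. Let $O$ be a ball centered at the origin of a Darboux chart, and let $\chi$ be a cutoff function supported in the chart and equal to $1$ on $O$. The function $\ell_0=\pi(|z_1|^2-|z_2|^2)$ generates the loop
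\[
A_t=\operatorname{diag}(e^{2\pi it},e^{-2\pi it},1,\dots,1)\in SU(n).
\]
Since $SU(n)$ is simply connected, there is a smooth family $A_{s,t}\in SU(n)$, $(s,t)\in[0,1]\times S^1$, with $A_{1,t}=A_t$ and $A_{0,t}=A_{s,0}=\id$. For fixed $t$, the path $s\mapsto A_{s,t}$ is generated by quadratic Hamiltonians $P_{s,t}$, and $P_{s,0}=0$. Let $s\mapsto\psi_{s,t}$ be the isotopy of $M$ generated by $\chi P_{s,t}$.

We have $\psi_{0,t}=\psi_{s,0}=\id$, so $t\mapsto\psi_{1,t}$ is a contractible loop in $\Ham(M)$. It agrees with $A_t$ on $O$, because unitary maps preserve $O$. Hence it has a generator equal to $\ell_0$ on $O$. Subtracting a constant gives $K$ and $\ell$ satisfying 1 and 2.

The function $\ell$ is not constant. Replacing $K(x,t)$ by $-K(x,-t)$ if necessary, we may assume that $\ell$ is negative somewhere. Let $H\geq0$ be a non-zero function of $|z_1|^2,\dots,|z_n|^2$ with compact support in $O\cap\{\ell<0\}$.

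In both cases $\{H,\ell\}=0$. After multiplying $H$ by a small positive constant, $\varphi^1_H\neq\id$. Since $c(-H)\leq0$, non-degeneracy gives $c(H)>0$.
\end{proof}

The next proof first finds a function $G$ concentrated near one level set of $\ell$, whose spectral invariant stays bounded below. The slicing is in the spirit of the non-displaceable fiber theorem of \cite{EP}.

\begin{proof}[Proof of Theorem~\ref{thm:sign}, part 2]
With the notation of Lemma~\ref{lem:loop}, put
\[
\kappa:=\tfrac12\min\Big\{c(H),\ \min_{\supp H}(-\ell)\Big\}>0,\qquad\eta:=\min\{\kappa/2,\ \varepsilon/4\}.
\]
Let $\{\rho_j\}_{j\in\Z}$ be a partition of unity on $\R$ with $\supp\rho_j\subset((j-1)\eta,(j+1)\eta)$. Put $H_j:=\rho_j(\ell)H$, extended by zero outside $O$. Only finitely many $H_j$ are non-zero.

Let $H_{\rm ev}$ and $H_{\rm odd}$ be the sums of the $H_j$ over even and odd $j$. They Poisson commute, and each is a sum of disjointly supported non-negative functions. By subadditivity and Theorem~\ref{thm:formula},
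\[
2\kappa\leq c(H)\leq c(H_{\rm ev})+c(H_{\rm odd})\leq2\max_jc(H_j).
\]
Let $G$ be one of the $H_j$ with $c(G)\geq\kappa$, and let $-\lambda$ be a value of $\ell$ on $\supp G$. Then $\lambda\geq2\kappa$, and $\supp G$ lies in the open set $O':=\{x\in O:|\ell(x)+\lambda|<2\eta\}$.

Choose $\theta:M\to[0,1]$, supported in $O'$ and equal to $1$ near $\supp G$, and define
\[
F:=(1-\theta)(K+\lambda).
\]
The supports of $F$ and $G$ are disjoint, and $\|F-(K+\lambda)\|\leq2\eta$.

Since $\{G,K(\cdot,t)\}=0$ for all $t$, we have $K\#G=K+G$. By invariance and the first property of $K$, we get $c(K)=0$ and $c(K+G)=c(G)$. Stability now gives
\[
|c(F)-\lambda|\leq2\eta,\qquad|c(F+G)-\lambda-c(G)|\leq2\eta .
\]
Hence $c(F)\geq\kappa$ and $c(F+G)\geq c(F)+c(G)-4\eta\geq c(F)+c(G)-\varepsilon$.
\end{proof}

\subsection{Spectral killers on surfaces of positive genus.}

Here we follow the strategy of \cite{Sey,Tan}, and construct spectral killers by comparing the actions and degrees of orbits in a collar. In contrast with \cite{HLS,GT}, the supports need not lie in disjoint incompressible domains. For instance, one of them may be an annulus around a disk containing another.

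\begin{prop}\label{prop:surface}
Let $M$ be a surface of positive genus and let $0\neq a\in H_*(M)$. Let $F$ be any Hamiltonian, and let $\rho:M\to[0,1]$ be smooth with support disjoint from $\supp F$. If $\lambda\geq\max\{0,c(F;a)\}$, then $c(F+\lambda\rho;a)\leq\lambda$.
\end{prop}

\begin{proof}
Choose a compact subsurface $V$ containing $\supp F$ in its interior, and an outer collar $N\cong[0,r_1]\times\partial V$, such that $V\cup N$ is disjoint from $\supp\rho$. We choose the collar coordinate $r$ so that it measures area on each annulus of $N$.

Fix $\eta>0$. Let $\sigma:M\to[0,1]$ be a smooth function equal to $0$ on $V$ and to $1$ outside $V\cup N$. On $N$ we take it to be a function of $r$ such that, for some small $r_0\in(0,r_1)$,
\[
\sigma'>0\text{ on }(0,r_1),\quad\sigma''\geq0\text{ on }[0,r_0],\quad\sigma''<0\text{ on }(r_0,r_1),\quad\sigma(r_0)\leq\eta .
\]
The function $g(s):=c(F+s\sigma;a)$ is Lipschitz. We claim that
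\begin{equation}\label{eq:slope}
g'(s)\leq\eta\quad\text{for almost every $s>0$ with $g(s)>s$.}
\end{equation}

Fix $s>0$ with $g(s)>s$. For a non-degenerate Hamiltonian on $M$, the invariant $c(\cdot\,;a)$ is the action of an orbit of degree $0$, $1$ or $2$. Approximate $F+s\sigma$ in $C^\infty$ by non-degenerate Hamiltonians. It follows that $g(s)$ is the action of an orbit $x$ of $F+s\sigma$ which is a limit of non-degenerate orbits of degree at most $2$. There are three cases.
\begin{enumerate}
\item \underline{$x\subset V$}: Then $g(s)\in\spec(F)$.

\item \underline{$x\subset\{\sigma=1\}$}: Then $x$ is constant and has action $s$. This is impossible, since $g(s)>s$.

\item \underline{$x$ covers a circle $\{r=\mathrm{const}\}$ with $0<r<r_1$}: Since $\pi_1(M)$ is torsion-free, this circle is contractible, and so bounds a unique embedded disk. The enclosed area $A(r)=\mathrm{const}\pm r$ is a coordinate on the annulus containing $x$. Write $s\sigma=\phi(A)$ on this annulus. At $x$ we have $\phi'(A)=-k$ for a non-zero integer $k$, and the action of $x$ is $s\sigma(r)+kA(r)$. The action exceeds $s$, so $k\geq1$.

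We show that $r\leq r_0$. In the frame of action-angle coordinates, the linearized flow along $x$ is the shear generated by the quadratic form $\frac12\phi''(A)\,dA^2$. Conjugation by a constant diagonal matrix makes this form as small as we like. If $r>r_0$, then $\phi''(A)<0$, and the nearby non-degenerate forms have Morse index $1$ or $2$. So nearby non-degenerate paths have degree $1$ or $2$ in this frame. The frame makes $k$ clockwise turns relative to a trivialization over the disk, which adds $2k$ to the degree. The orbits converging to $x$ would then have degree at least $2k+1\geq3$, a contradiction.

Thus $r\leq r_0$, and $r$ is a critical point of $s\sigma+kA$, which is convex on $[0,r_0]$. Therefore
\[
g(s)=\mu(s):=\min_{0\leq r\leq r_0}\big(s\sigma(r)+kA(r)\big).
\]
The function $\mu$ is $\eta$-Lipschitz, and depends only on $k$ and on the annulus.
\end{enumerate}
So the set $\{s>0:g(s)>s\}$ is covered by $g^{-1}(\spec(F))$ and countably many sets $\{g=\mu\}$. The derivative of a Lipschitz function vanishes almost everywhere on the preimage of a null set. Applying this to $g$ and to each $g-\mu$ proves \eqref{eq:slope}.

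Let $s_0$ be the largest $s\in[0,\lambda]$ with $g(s)\leq s$, or $s_0=0$ if there is none. In both cases $g(s_0)\leq\lambda$, and $g(s)>s$ on $(s_0,\lambda]$. Since $\rho\leq\sigma$, \eqref{eq:slope} gives
\[
c(F+\lambda\rho;a)\leq g(\lambda)\leq\lambda+\eta\lambda .
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sign}, part 1]
Put $\lambda:=\max_ic(F_i;a_i)$. If $\lambda<0$, then \eqref{eq:max} follows from subadditivity. Otherwise, choose disjointly supported functions $\chi_i:M\to[0,1]$ with $\chi_i=1$ near $\supp F_i$. Proposition~\ref{prop:surface}, with $\rho=1-\chi_i$, gives $c(F_i-\lambda\chi_i;a_i)\leq0$. Since $\sum\chi_i\leq1$, stability and subadditivity yield
\[
c\Big(\sum_iF_i;\,a_1*\dots*a_L\Big)\leq\lambda+\sum_ic(F_i-\lambda\chi_i;a_i)\leq\lambda .\qedhere
\]
\end{proof}

\section{Poisson brackets and the multiplicity of a cover}

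The following lemma combines Corollary~\ref{cor:disp} with the method of \cite{EPZ,Pol}. The new point in the proof of Theorem~\ref{thm:pb} is the choice of the functions to which it is applied.

\begin{lemma}\label{lem:chain}
Let $e,\theta>0$ and $P\geq0$. Let $G_0,\dots,G_K$ be continuous functions on $M$ with $G_0=0$ and $G_K\geq\theta$. Assume that for each $k<K$:
\begin{enumerate}
\item the set $\{G_{k+1}>G_k\}$ is covered by finitely many pairwise disjoint open sets of displacement energy at most $e$;
\item the pair $(G_k,G_{k+1})$ is a uniform limit of smooth pairs whose Poisson brackets have norm at most $P$.
\end{enumerate}
Then $\theta^2\leq K^2eP$.
\end{lemma}

\begin{proof}
For smooth autonomous $A$ and $B$, the Hamiltonian
\[
A\#\big(B\circ\varphi_A^{1/2}\big)=A+B\circ\varphi_A^{1/2-t}
\]
differs from $A+B$ by at most $|t-\frac12|\cdot\|\{A,B\}\|$ at time $t$. By stability, subadditivity and invariance,
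\[
c(A+B)\leq c(A)+c(B)+\tfrac14\|\{A,B\}\| .
\]
We apply this to the approximations in assumption 2 and pass to the limit. For every $s>0$ we get
\[
c(sG_{k+1})\leq c(sG_k)+c\big(s(G_{k+1}-G_k)\big)+\tfrac14s^2P .
\]
For any $\varepsilon>0$, the function $s(G_{k+1}-G_k)-\varepsilon$ is bounded above by a smooth function supported in the disjoint union from assumption 1. Hence $c(s(G_{k+1}-G_k))\leq e$, by Corollary~\ref{cor:disp}. Summing over $k$ gives
\[
s\theta\leq c(sG_K)\leq Ke+\tfrac14Ks^2P .
\]
The choice $s=2Ke/\theta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pb}]
Write $m$, $d$ and $e$ for $m(\cU)$, $d(\cU)$ and $e(\cU)$. Let $f=(f_1,\dots,f_N)$ be a partition of unity subordinate to $\cU$, and let $p$ be the corresponding maximum in the definition of $pb(\cU)$. Consider the convex set
\[
Z:=\{x\in\R^N:\max_ix_i-\min_ix_i\leq1\}.
\]
Since $\sum df_i=0$, adding a common constant to the $x_i$ does not change $\sum x_i\,df_i$. For $x\in Z$ we may therefore assume $|x_i|\leq\frac12$. By the chain rule, smooth functions $g,\tilde g$ on $\R^N$ whose gradients lie in $Z$ at all points of $f(M)$ satisfy
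\begin{equation}\label{eq:bracket}
\|\{g\circ f,\tilde g\circ f\}\|\leq p/4 .
\end{equation}

\emph{The degree bound.} Color the sets greedily with colors $1,\dots,d$, so that sets of the same color are disjoint. Let $G_k$ be the sum of the $f_i$ of color at most $k$. Lemma~\ref{lem:chain} applies with $K=d$, $\theta=1$ and $P=p/4$, and gives $p\geq4/(d^2e)$.

\emph{The multiplicity bound.} Put $K:=2m$ and $\eta:=1/K$. Given $v\in[0,\infty)^N$, lay intervals of lengths $v_1,\dots,v_N$ side by side:
\[
S_0:=0,\qquad S_i(v):=v_1+\dots+v_i,\qquad I_i(v):=[S_{i-1}(v),S_i(v)].
\]
For $\tau\geq0$ and $k=0,\dots,K$, define
\[
g_\tau(v):=\sum_i\Big(\big|I_i(v)\cap[0,\tau]\big|-\eta\Big)_+,\qquad G_k:=g_{k\eta}\circ f,
\]
where $|\cdot|$ is length and $y_+:=\max\{y,0\}$. Then $G_0=0$. At most $m$ of the $f_i$ are non-zero at any point, so
\[
G_K=\sum_i(f_i-\eta)_+\geq1-m\eta=\tfrac12 .
\]

We check assumption 1 of Lemma~\ref{lem:chain}. For fixed $k$, the open sets
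\[
O_i:=\{S_{i-1}\circ f<k\eta<S_i\circ f\}\subset\{f_i>0\}\subset U_i
\]
are pairwise disjoint. At a point outside their union, each interval $I_i$ lies in $[0,k\eta]$ or in $[k\eta,1]$. An interval of the first kind contributes equally to $G_k$ and $G_{k+1}$. An interval of the second kind meets $[0,(k+1)\eta]$ in length at most $\eta$, so it contributes to neither. Hence $G_{k+1}=G_k$ outside $\bigcup_iO_i$.

We check assumption 2. The function $g_\tau$ is continuous and piecewise linear, and $g_0=0$. Let $\tau>0$. Where $S_{j-1}<\tau<S_j$, we have
\[
g_\tau(v)=\sum_{i<j}(v_i-\eta)_++\big(\tau-v_1-\dots-v_{j-1}-\eta\big)_+ .
\]
Where $S_N<\tau$, we have $g_\tau(v)=\sum_i(v_i-\eta)_+$. So almost everywhere on $(0,\infty)^N$, the gradient of $g_\tau$ lies in $\{0,1\}^N\cup\{-1,0\}^N\subset Z$.

Let $\phi$ be a smooth probability density with compact support in $(0,\varepsilon)^N$. The mollification $v\mapsto\int g_\tau(v+w)\phi(w)\,dw$ is smooth near $[0,\infty)^N$, and its gradient there lies in $Z$ by convexity. It converges uniformly to $g_\tau$ as $\varepsilon\to0$. By \eqref{eq:bracket}, assumption 2 holds with $P=p/4$.

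Lemma~\ref{lem:chain} now gives $\frac14\leq(2m)^2\,e\,p/4$, that is, $p\geq1/(4m^2e)$. Taking the infimum over $f$ proves both bounds.
\end{proof}

\end{document}
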